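# Original Lorentz Mirror Model: Normal Transport and the 2/3 Law in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Lorentz mirror model, rays move deterministically through a frozen random environment, and the conductance of a sample is the number of rays that cross it. Normal transport and the variance-to-mean ratio $2/3$ have been proved for a hierarchical version of the model and conjectured for the lattice model itself. We prove both for the lattice model, with a uniformly random pairing at every vertex, in every sufficiently high dimension. The mean conductance is asymptotic to a positive constant times (cross-section)/(length). The variance-to-mean ratio tends to $2/3$ for every aspect ratio, and the fluctuations are Gaussian. The value $2/3$ comes from an exact switching identity, and no closure assumption is used.

---

Whether a deterministic microscopic dynamics obeys Fick's law is a basic question of nonequilibrium statistical mechanics [1]. The Lorentz mirror model [2] poses it in a bare form: the scatterers are drawn once, and nothing random happens afterwards. The stationary current through a sample is proportional to the number of trajectories that cross it [3,4]. Simulations [4] and a multiscale calculation with a closure assumption [5] support normal transport in $d=3$. Fick's law has been proved for a different lattice Lorentz gas [3].

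Lefevere and Tasaki [6] introduced a hierarchical version of the model and proved two-sided normal-transport bounds for it in $d\ge3$. They conjectured that the variance-to-mean ratio of the conductance tends to $2/3$ in both the hierarchical and the original model. Field theory gives the same value in $d=2$ [7]. Lefevere and Madrid [8] have since proved the $2/3$ law and a large deviation principle for the hierarchical model in $d\ge3$, leaving its central limit theorem open. For the lattice model, the closest rigorous result we know is due to Elboim, Gloria and Hernández [9]. They show that a ray is diffusive up to time $e^{\log^2(1/p)}$ when $d\ge4$ and the mirror density $p$ is small.

In this Letter we remove the hierarchical approximation. We prove normal transport, the $2/3$ law and a central limit theorem for the original model of [6], in fixed high dimension and at arbitrarily large sizes.

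*Original Lorentz mirror model.*— Consider the slab $\{1,\dots,L\}\times(\mathbb Z/\ell\mathbb Z)^{d-1}$, with cross-section $A=\ell^{d-1}$. Attach an external edge to each vertex of its left and right faces, so that every vertex has $2d$ half-edges. At each vertex, independently, choose one of their $(2d-1)!!$ pairings uniformly at random. A ray that arrives along a half-edge leaves along its partner.

The conductance $\mathcal C$ is the number of rays that enter on the left and leave on the right. We write $\bar\mu$ and $\bar v$ for its mean and variance. The case $\ell=L$ is the cube of [6].

*Normal transport and the 2/3 law.*— Our result is the following.

**Theorem.** *There is $d_0$ such that, for each $d\ge d_0$, there is $\kappa\in(0,\infty)$ with the following property. As $L\to\infty$, uniformly in $\ell\ge L^{9/10}$,*
$$\bar\mu=\kappa\,\frac AL\,\bigl[1+O(L^{-9/10})\bigr],\tag{1}$$
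$$\frac{\bar v}{\bar\mu}=\frac23+O(L^{-9/10}),\tag{2}$$
$$\frac{\mathcal C-\bar\mu}{\sqrt{\bar v}}\ \longrightarrow\ \mathcal N(0,1)\quad\text{in distribution.}\tag{3}$$

The complete proof is in End Matter. We first derive the exact identities behind (2).

*The switching identity.*— Let $I_e$ indicate that the ray entering through the left external edge $e$ crosses, so that $\mathcal C=\sum_eI_e$. Reveal this ray step by step, and let $\mathcal H_t$ record its first $t$ steps. Define the martingales $p_t=\mathbb E[I_e|\mathcal H_t]$ and $M_t=\mathbb E[\mathcal C|\mathcal H_t]$, and write $\Delta p_t=p_{t+1}-p_t$ and $\Delta M_t=M_{t+1}-M_t$. Since $I_e^3=I_e$,
$$\operatorname{Cov}(\mathcal C,I_e)=\sum_t\mathbb E[\Delta M_t\,\Delta p_t],\qquad
\mathbb EI_e-(\mathbb EI_e)^3=\sum_t\mathbb E\bigl[3p_t(\Delta p_t)^2+(\Delta p_t)^3\bigr].\tag{4}$$

Suppose the ray has just reached a vertex $z$ along the half-edge $f_0$, and let $f_1\neq f_2$ be two possible exits. Sample an environment $\omega$ conditioned on $\mathcal H_t$ and on the pair $f_0f_1$. Let $f_3$ be the partner of $f_2$. The *switch* replaces the pairs $f_0f_1,f_2f_3$ by $f_0f_2,f_1f_3$. The resulting environment $\omega'$ has the law conditioned on $\mathcal H_t$ and on $f_0f_2$.

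The *arm* of $f_j$ is the trajectory that leaves $z$ along $f_j$, stopped when it leaves the slab or returns through one of these four half-edges. The arm of $f_0$ ends on the left. Let $O$ be the event that the other three arms all leave the slab. On $O$, put $\sigma_j=1$ if the arm of $f_j$ leaves on the right, and $\sigma_j=0$ otherwise. Then
$$I_e(\omega)-I_e(\omega')=(\sigma_1-\sigma_2)\mathbf 1_O,\qquad
\mathcal C(\omega)-\mathcal C(\omega')=2\sigma_3(\sigma_1-\sigma_2)\mathbf 1_O.\tag{5}$$
Indeed, on $O$ the four arms contribute $\sigma_1+\sigma_2+\sigma_3-2\sigma_2\sigma_3$ crossings to $\omega$. Their contribution to $\omega'$ is the same expression with $1$ and $2$ exchanged. Off $O$, two arms are joined to each other, and the ray leaves along the remaining arm in both environments.

Heuristically, the third arm is independent of the other two and leaves on the right with probability close to $p_t$. Then (5) gives $\Delta M_t\simeq2p_t\Delta p_t$. The two sums in (4) are therefore in the ratio $2:3$, and summing over $e$ gives the $2/3$ law. The conductivity does not enter.

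*Loss of memory.*— To justify this we show that, apart from events of very small probability, the steps of a ray agree with those of a stationary process of finite range. The proof is an induction on the time scale. Its main difficulty is that a ray which meets its distant past might be guided along it. We show that the old path has gaps which such a ray must cross, and that the ray escapes through them.

The strategy of an induction with an escape estimate is due to Elboim and Sly [10], and was adapted to mirrors in [9]. Driving the ray by independent noise follows [9,11]. Our escape estimate uses the classical last-exit decomposition for capacity, and capacity estimates also play a central role for the once-reinforced walk in [12]. No result of these papers is used as an input.

*Discussion.*— The Theorem confirms, in high dimensions, the predictions of [6] for the original model, including the independence of $2/3$ from the aspect ratio. The conductivity is $\kappa=d\rho s^2$. Here $\rho$ is the probability that a given edge of $\mathbb Z^d$ lies on an infinite trajectory, and $s^2$ is the variance per step of one coordinate, defined in End Matter.

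The threshold $d_0$ is enormous, and we have not tried to reduce it. The proof needs very fast polynomial decay of return probabilities, so it does not reach $d=3$. Identities (4) and (5) hold in every dimension, however, and only the decoupling of the arms in Lemma 6 would have to be replaced to obtain (2) from (1). We do not treat other pairing rules, higher cumulants or large deviations.

## End Matter

The main step is Theorem 1, which concerns a single ray. We deduce (1)–(3) from it in the last three paragraphs.

Fix $\alpha=10^7$, $D=40\alpha$ and $\varepsilon=1/(1000D)$. We choose a large $T_0$ next, and $d_0$ last. Until the end of the proof of Theorem 1, constants and the meaning of "large" do not depend on $d$ or $\ell$.

Place pairings on the whole cylinder $\mathbb Z\times(\mathbb Z/\ell\mathbb Z)^{d-1}$, where $3\le\ell\le\infty$ and $\ell=\infty$ means $\mathbb Z^d$. Let $|x-y|$ be the graph distance. For a path $X$, the symbol $X[a,b]$ denotes a segment or its vertex set.

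*Walkers.*— Let $\xi_t$, $t\in\mathbb Z$, be independent uniform orderings of the $2d$ unit vectors. Let $v_t$ be the first entry of $\xi_t$, and let $\mathcal F_t=\sigma(\xi_u:u\le t)$.

A *walker* makes step $t$ by pairing its arrival half-edge with the first other unpaired half-edge in the order $\xi_t$, and leaving along it. A uniform pairing conditioned on some of its pairs is uniform on the remaining half-edges. This procedure therefore reveals the environment with the correct law. It also does so for several walkers with independent noises, moved one at a time.

The *fresh walker* $W^a$ starts from the origin at time $a$, in its own unexplored environment, with first step $v_{a+1}$. It dies when it would repeat its first edge. Put $W=W^0$. Every event concerning $W^a_t$ includes the requirement that $W^a$ be alive at time $t$.

A *trail* is a path with no repeated edge. Its weight $w(\gamma)$ is the probability that the environment pairs its consecutive edges, in which case we call it *guided*. For a trail $\gamma$ of $n$ steps from the origin, $\mathbb P(W[0,n]=\gamma)=w(\gamma)/2d$. Different backward extensions of the same length correspond to disjoint events. Translation invariance thus gives, for every set $E$ of step sequences,
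$$\mathbb P(\text{steps of }W[t,t+s]\text{ lie in }E)\le\mathbb P(\text{steps of }W[0,s]\text{ lie in }E).\tag{6}$$

A pair of times $i<j$ is a *near return* of a path $X$ if $|X_j-X_i|<(j-i)^{1/4}$. Its *lag* is $j-i$, and it *covers* the times in $[i,j]$.

**Theorem 1.** *For $d\ge d_0$ and $1\le s\le\ell^{10/3}$,*
$$\sup_x\mathbb P\bigl(|W_s-x|<s^{1/4}\bigr)\le\varepsilon s^{-\alpha},\tag{H$_s$}$$
$$\mathbb P\bigl(\text{the near returns of }W[0,s]\text{ cover more than }s/10\text{ times}\bigr)\le s^{-\alpha/2}.\tag{K$_s$}$$

Suppose that these bounds hold for $s<T$. A walker can die only after returning to its origin. Summing (H$_s$) and using (6), we obtain for $n<T$ and any $c$
$$\mathbb P(W\text{ is dead at time }n)\le2\varepsilon,\qquad
\mathbb P(c\text{ is covered by a near return of }W[0,n])\le3\varepsilon.\tag{7}$$

*A process of finite range.*— Fix a large integer $\tau$ with $4\tau\le\ell$. A *window* is a time interval of $\tau$ steps. A segment of a walker is *regular* if:

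1. it has no near return of lag at least $\tau/10$;
2. in each window, the near returns lying inside that window cover at most $\tau/10$ times;
3. in each window, $v_{t+1}$ is opposite to step $t$ for at most $\tau/10$ pairs of consecutive steps.

Subsegments of regular segments are regular. For any walker, condition 3 fails in a given window with probability at most $2^\tau(2d)^{-\tau/10}\le e^{-\tau}$. If $\tau<T$ and (H$_s$), (K$_s$) hold for $s<T$, then (6) gives
$$\mathbb P(W[0,n]\text{ is irregular for some }n<T)\le T^2(\tau/10)^{-\alpha}+T\tau^{-\alpha/2}+Te^{-\tau}\le T^2\tau^{-\alpha/2}.\tag{8}$$

Let $\eta_t$ be step $t$ of $W^a$, where $a$ is the smallest integer in $[t-2\tau,t-\tau]$ such that $W^a$ is alive at $t$ and regular on $[a,t]$. If there is no such $a$, put $\eta_t=v_t$.

The sequence $\eta$ is stationary, and $\eta_t$ depends only on $\xi_{t-2\tau+1},\dots,\xi_t$. It does not depend on $\ell$, and its law is invariant under signed permutations of the axes. Put $S_n=\eta_1+\dots+\eta_n$.

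**Lemma 2.** *Let $X$ be a walker driven by $\xi$, with $X[t-3\tau,t]$ regular. Suppose that no vertex of $X[t-2\tau,t-1]$ was visited by $X$ before time $t-3\tau$, or is visited by another walker. Then $X_t-X_{t-1}=\eta_t$.*

In particular, a regular fresh walker follows $\eta$ from its $3\tau$-th step on.

*Proof.* Call an interior time $c$ of a regular segment *clean* if it is uncovered and $v_{c+1}$ is not opposite to step $c$. A near return that is not inside a given window covers only those times of the window that lie within $\tau/10$ of its ends. Hence more than half of the times $b,\dots,b+\tau-1$ of any window $[b,b+\tau]$ are clean.

Let $c\ge t-2\tau$ be clean for $X$. The vertex $X_c$ is new, so step $c+1$ is $v_{c+1}$. Before time $t$, the walker then meets neither its own path up to time $c$ nor another walker. Thus $X$ and $W^c$ make the same steps in $(c,t]$.

Choosing $c\in[t-2\tau,t-\tau)$ shows that the integer $a$ in the definition of $\eta_t$ exists. The walkers $X$ and $W^a$ have a common clean time $c\in[t-\tau,t)$. Both therefore make step $t$ of $W^c$. ∎

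**Lemma 3.** *Suppose that (H$_s$), (K$_s$) hold for $s\le6\tau$. For $n\ge100\tau$ and $b\ge1$,*
$$\sup_x\mathbb P(|S_n-x|\le b)\le Cb^D\min(n/\tau,\ell^2)^{-D/2}.$$

*Proof.* For $c\in4\tau\mathbb Z$, put $F_c=\eta_c+\dots+\eta_{c+2\tau-1}$ and $G_c=W^c_{c+2\tau-1}$, with $G_c=0$ if this walker has died.

Run $W^{c-3\tau}$ until time $c+2\tau$. By (7) and (8), with probability at least $1-10\varepsilon$ it is alive and regular, and both $c-1$ and $c$ are clean. Lemma 2 and its proof then give $F_c=v_c+G_c$.

Condition on all $\xi_t$ with $t\notin4\tau\mathbb Z$. This fixes the $G_c$. The sum $S_n$ becomes a sum of independent variables, among which are the $F_c$ with $1\le c\le n-2\tau$. Call $c$ *active* if the conditional probability of $F_c\ne v_c+G_c$ is at most $20\varepsilon$. This depends only on the $\xi_t$ with $0<|t-c|<2\tau$. Different $c$ are thus active independently, each with probability at least $1/2$.

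Split the axes into $D$ groups, each with at least $d/(2D)$ members. Let $\pi(x)\in(\mathbb Z/\ell\mathbb Z)^D$ list the sums of the coordinates of $x$ in each group. The vector $\pi(v_c)$ equals each of the $2D$ unit vectors with probability at least $1/(4D)$. For active $c$, the same holds for $\pi(F_c-G_c)$ with probability at least $1/(8D)$. Its law is therefore a mixture giving weight $1/4$ to a simple random walk step.

Consequently $\pi(S_n)$ is a mixture of translates of $m$-step simple random walks, where $m$ dominates a binomial variable with parameters $\lfloor n/4\tau\rfloor-1$ and $1/8$. For $m\ge1$, the point probabilities of such a walk are at most $C\min(m,\ell^2)^{-D/2}$. A ball of radius $b$ projects onto at most $(3b)^D$ points. The binomial lower-tail bound completes the proof. ∎

*Escape from the past.*— Let $T_0<T\le\ell^{10/3}$, and assume (H$_s$), (K$_s$) for $s<T$. Put
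$$\tau=\lceil T^{1/200}\rceil,\qquad r=\lceil T^{4/\alpha}\rceil,\qquad k=1000,\qquad K=2r\tau^2.$$
For large $T_0$ we have $3r<\tau^{1/4}$, $(10r)^k\le\tau$ and $r^{\alpha-1}\ge T^3$.

A vertex $y$ is *free* for a set $Q$ if
$$\mathbb P(y+W_s\in Q\text{ for some }1\le s\le r)\le1/8.$$
Every vertex farther than $r$ from $Q$ is free. Summing the hitting probability over $y$ shows that, for any set $B$,
$$\#\{y\in B:y\text{ is not free for }Q\}\le8r\,\#\{x\in Q:\operatorname{dist}(x,B)\le r\}.\tag{9}$$

**Lemma 4.** *If $Q$ is a regular segment of a walker $X$, every connected set of vertices that are not free for $Q$ has diameter at most $4\tau$.*

*Proof.* Suppose that such a set has larger diameter. It contains vertices within distance $r$ of $X_i$ and of $X_j$, for some $j>i+3\tau$. Choose an uncovered time $c\in[i+\tau,i+2\tau]$. Let $Q^-$ and $Q^+$ be the parts of $Q$ up to $c$ and from $c$ on.

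Since $2r<\tau^{1/4}$, the function $\operatorname{dist}(\cdot,Q^-)-\operatorname{dist}(\cdot,Q^+)$ is negative at the first vertex and positive at the second. It changes by at most $2$ along an edge. The set therefore contains a vertex $y$ at which its absolute value is at most $1$.

Let $s\ge1$. A point $X_u\in Q^+$ within distance $s$ of $y$ is within $2s+1$ of $Q^-$. As $c$ is uncovered, $u-c\le(3s)^4$. The same argument applies to $Q^-$. So at most $163s^4$ points of $Q$ lie within distance $s$ of $y$.

By (H$_s$), the hitting probability from $y$ is at most $\sum_s163\varepsilon s^{4-\alpha}<1/8$. Thus $y$ is free, a contradiction. ∎

From now on in this induction, $X=W$. A time $a$ is a *success* if $X_a+W^a$ is alive and outside $X[0,a]$ at all times $a+1,\dots,a+\tau$. Note that $X$ follows $X_a+W^a$ until the latter first hits $X[0,a]$.

**Lemma 5.** *Let $t_0$ be a stopping time, and write $X[0,t_0-1]=Q\cup R$ with $Q,R$ determined by $\mathcal F_{t_0}$. Let $t^*$ be the first time at which $X[t_0,t^*]$ contains $K$ distinct vertices free for both $Q$ and $R$. Then*
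$$\mathbb P\bigl(t^*\le T\text{ and }[t_0,t^*]\text{ contains no success}\bigm|\mathcal F_{t_0}\bigr)\le\tau e^{-\tau}.$$

*Proof.* Let $q_a$ be the conditional probability, given $\mathcal F_a$, that $a$ is a success. Fix a history with $t^*\le T$, and put $V=X[0,t^*]$ and $U=X[t_0,t^*]$.

Start an independent fresh walker from one of the $K$ free vertices. With probability at least
$$1-2\varepsilon-\tfrac28-(T+1)\sum_{s\ge r}\varepsilon s^{-\alpha}\ge\tfrac12,$$
it survives $r+\tau$ steps, avoids $Q\cup R$ at times $1,\dots,r$, and avoids $V$ at times $r,\dots,r+\tau$. Its last visit to $V$ in this period is then at some time $s<r$ and some vertex $x\in U$.

Sum over the $K$ starting vertices. For fixed $s$, $x$ and steps of the walker, at most one starting vertex contributes. By (6),
$$\frac K2\le r\sum_{x\in U}\mathbb P(x+W_u\notin V\text{ for }1\le u\le\tau)\le r\sum_{a=t_0}^{t^*}q_a,$$
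where $V$ is held fixed in the middle expression. The last inequality uses $X[0,a]\subset V$.

Hence some residue class modulo $\tau$ has $\sum q_a\ge\tau$. Success at $a$ is decided by time $a+\tau$. Along a fixed class, the product of the factors $e^{q_a}\mathbf 1_{\{a\text{ is not a success}\}}$ is therefore a nonnegative supermartingale. It reaches $e^\tau$ with probability at most $e^{-\tau}$. A union bound over the classes proves the lemma. ∎

*Proof of Theorem 1.*— First let $s\le T_0$. If $|x|\ge2s$, the event in (H$_s$) is empty. Otherwise $x$ has fewer than $2s$ nonzero coordinates. With probability $1-O(T_0^2/d)$, the first $s$ steps use distinct axes, none of which is among these. Then $|W_s-x|\ge s$, and there is no near return. Both bounds hold once $d_0$ is large.

Now let $T>T_0$, and assume both bounds for $s<T$. We proceed in four steps.

**Step 1: there are few stages.** We cut $X$ into stages, stopping at time $T$ or at death. The first stage begins at $t_1=1$.

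In stage $j$, let $a$ be the first success at or after $t_j$. The next stage begins at the first time $t_{j+1}\ge a+\tau$ at which $X[a,t_{j+1}]$ is irregular or $X_{t_{j+1}}$ is within distance $3r$ of $X[0,a]$. This is a stopping time.

Call $X[t_j,a+\tau-1]$ the *rough piece* of the stage and $X[a+\tau,t_{j+1}-1]$ its *smooth piece*. If there is no success, the rest of the path is rough. We also count $\{X_0\}$ as a rough piece. Smooth pieces are regular and lie more than $3r$ apart.

Stage $j$ can end by time $T$ only if one of the following occurs for some $a\in[t_j,T]$:

- $W^a$ becomes irregular in fewer than $T$ steps;
- $X_a+W^a$ comes within $3r$ of $X[0,a]$ after at least $\tau$ and fewer than $T$ steps.

The walker $W^a$ is independent of $\mathcal F_a$. By (8) and (H$_s$), the probability of these events given $\mathcal F_{t_j}$ is at most $T^4\tau^{-\alpha/2}\le T^{4-\alpha/400}$. Hence $k$ stages end by time $T$ with probability at most $T^{-2\alpha}$.

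**Step 2: rough pieces are short.** Apply Lemma 5 at time $t_j$, with $Q$ and $R$ the unions of the earlier smooth and rough pieces. Except with probability $k\tau e^{-\tau}$, in each of the first $k$ stages there is a success by time $t^*$ whenever $t^*\le T$. We work on this event.

Let $\delta$ be the sum of the diameters of the earlier rough pieces. Divide space into shells of width $5\tau$ around $X_{t_j}$. Since the smooth pieces are more than $3r$ apart, the conclusion of Lemma 4 holds for their union $Q$. Each shell crossed by $X$ thus supplies a vertex free for $Q$.

This vertex is also free for $R$ unless the shell comes within $r$ of $R$, which happens for at most $\delta/(5\tau)+3k$ shells. So, up to time $t^*$, the walker stays within $\delta+5\tau(K+3k+1)$ of $X_{t_j}$. The new rough piece lies within $\delta+11\tau K$ of that vertex.

One stage therefore replaces $\delta$ by at most $3\delta+22\tau K$. Throughout the first $k$ stages, each rough piece stays within distance $\tau^4$ of its starting vertex.

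By condition 1, each smooth piece has at most $(4\tau^4)^4+1$ vertices in a ball of radius $2\tau^4$. By (9), the number of vertices in the new rough piece is at most
$$K+8r|R|+8rk\cdot257\tau^{16}+\tau\le8r|R|+\tau^{17}.$$
Iterating gives $|R|\le(10r)^k\tau^{17}\le\tau^{18}$. A trail on at most $\tau^{18}$ vertices has at most $\tau^{36}$ steps, so this bounds the duration of each rough piece.

**Step 3: proof of (H$_T$).** Let $J$ consist of the times in the rough pieces, together with the $2\tau$ times following each piece. Outside an event of probability $2T^{-2\alpha}$, the set $J$ is a union of at most $k$ intervals, each containing at most $2\tau^{36}$ times.

Lemma 2 gives $X_t-X_{t-1}=\eta_t$ for $t\notin J$. If $X$ is alive at time $T$, then
$$|X_T-S_T|\le4k\tau^{36}\le T^{1/4}.$$
Since $\min(T/\tau,\ell^2)\ge T^{3/5}$, Lemma 3 yields
$$\mathbb P(|X_T-x|<T^{1/4})\le CT^{D/4-3D/10}+2T^{-2\alpha}\le\varepsilon T^{-\alpha}.$$

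**Step 4: proof of (K$_T$).** We now have (H$_s$) for all $s\le T$. By (6), a near return of lag at least $T/(100k)$ occurs with probability at most $T^2(T/100k)^{-\alpha}$.

Shorter near returns whose time intervals meet $J$ cover at most $k(2\tau^{36}+2T/100k)\le T/40$ times. Each remaining near return lies in a smooth piece, has lag less than $\tau$, and is also a near return of $S$.

Consider the event that $c$ is covered by a near return of $S$ of lag less than $\tau$. It depends only on the $\xi_t$ with $c-3\tau<t\le c+\tau$. Comparison with $W^{c-4\tau}$, using Lemma 2, (7) and (8), bounds its probability by $6\varepsilon$.

Apply Hoeffding's inequality in each residue class modulo $4\tau$. More than $T/20$ of these events occur with probability at most $4\tau e^{-c_0T/\tau}$, for an absolute constant $c_0>0$. For large $T_0$, the exceptional probabilities add up to less than $T^{-\alpha/2}$. ∎

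*The conductivity.*— From now on $d\ge d_0$ is fixed, and constants may depend on it. Let $\rho$ be the probability that $W$ never dies on $\mathbb Z^d$. By (7), $\rho\ge1-2\varepsilon$.

Let $y_t$ be the first coordinate of $\eta_t$, which has mean zero, and put $s_\tau^2=\sum_{j\in\mathbb Z}\mathbb E[y_0y_j]$. Lemma 3 with $\ell=\infty$ gives $\mathbb E|S_n|^2\ge cn/\tau$ for large $n$. By symmetry of the axes, $s_\tau^2\ge c'/\tau$ with $c'>0$.

Let $\eta'$ correspond to a scale $\tau'\in[\tau,2\tau]$. If $W[0,7\tau]$ is alive and regular at both scales, Lemma 2 gives $\eta_{7\tau}=\eta'_{7\tau}$. These two variables are independent of the event that $W$ is alive at time $\tau$, which has probability at least $1/2$. Later death and irregularity are controlled by (H$_s$) and (8). Therefore
$$\mathbb P(\eta_t\ne\eta'_t)\le\tau^{-102},\qquad |s_\tau^2-s_{\tau'}^2|\le C\tau^{-101}.$$
Summing over dyadic scales gives
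$$s_\tau^2=s^2+O(\tau^{-101}).\tag{10}$$
The lower bound $c'/\tau$ shows that $s^2>0$. We define $\kappa=d\rho s^2$.

*Exit from the slab.*— Set $\tau=\lceil L^{1/100}\rceil$ and $N=\lceil L^{5/2}\rceil$. For large $L$ we have $2N+1\le\ell^{10/3}$.

We use Gordin's martingale approximation [13]. Put $\chi_t=\sum_{j\ge1}\mathbb E[y_{t+j}|\mathcal F_t]$, so that $|\chi_t|\le2\tau$. The variables $m_t=y_t+\chi_t-\chi_{t-1}$ are martingale differences, with $|m_t|\le5\tau$ and $\mathbb Em_t^2=s_\tau^2$. Each depends on the latest $2\tau$ orderings. The same construction shows that the partial sums of $m_t^2-s_\tau^2$ differ from a martingale by $O(\tau^3)$.

Let a path start at time $n$ from an $\mathcal F_n$-measurable vertex of the slab with first coordinate $x$. Let it follow $\eta$ until it leaves the slab, after $\theta$ steps. Write $P$ for its probability of leaving on the right, given $\mathcal F_n$. Optional stopping, applied to the first coordinate plus $\chi_t$ and to the square of this sum, gives
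$$P=x/L+O(\tau/L),\qquad\mathbb E[\theta|\mathcal F_n]\le CL^2,\tag{11}$$
$$s_\tau^2\,\mathbb E[\theta|\mathcal F_n]=L^2P+O(\tau^3)\quad\text{if }x=O(\tau).\tag{12}$$
Iterating the second bound in (11) shows that $\theta$ has an exponential tail on the scale $L^2$.

Call a trail *atypical* in either of two cases:

- it has at most $2N$ steps and violates condition 1 or 2;
- it has $N$ steps and its first coordinate stays in an interval of length $L$.

By (8), Lemma 2 and the exponential tail for a slab of doubled length, $W$ has an atypical initial segment with probability at most $L^{-100}$.

Call a vertex $z$ *bad* if, for some choice of the pairing at $z$, an atypical trail through $z$ is guided. This depends only on the pairings at the other vertices. Sum the weights of atypical trails over their length and over the position of $z$ in them. Since there are $(2d-1)!!$ pairings at $z$,
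$$\mathbb P(z\text{ is bad})\le CN^2L^{-100}\le L^{-90}.\tag{13}$$

*Proof of normal transport.*— Let $\theta_e$ be the number of edges of the ray entering through the left edge $e$. This ray is a fresh walker, conditioned on its first step and stopped on leaving the slab. Except with probability $L^{-90}$, it has at most $N$ steps and follows $\eta$ after step $3\tau$. By (12),
$$L^2\,\mathbb EI_e=s_\tau^2\,\mathbb E[\theta_e;\,\theta_e\le2N]+O(\tau^3).\tag{14}$$

By left–right symmetry, $\sum_e\mathbb E[\theta_e;\theta_e\le2N]$ is the expected number of edges on rays that join two external edges and have length at most $2N$.

Consider an edge farther than $\tau$ from both faces. Its trajectory closes within $\tau$ steps with probability $1-\rho+O(\tau^{-100})$, by Theorem 1 on $\mathbb Z^d$. Apart from a further event of probability $O(\tau^{-100})$, it otherwise survives $N$ steps and leaves the slab within $N$ steps in both directions. The expected number of edges is therefore
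$$\rho\,dLA\,\bigl[1+O(\tau/L+\tau^{-100})\bigr].$$
Summing (14) over $e$ and using (10) gives $\bar\mu=\kappa(A/L)[1+O(\tau^3/L)]$. This proves (1). ∎

*Proof of the 2/3 law.*— Use the notation of (4) and (5). When the ray is at a vertex $z$ of the slab after $t$ steps, put
$$h=z_1/L,\qquad\beta_t=\mathbb P(z\text{ is bad}\,|\,\mathcal H_t)+L^{-90}.$$

**Lemma 6.** *At each such time,*
$$|p_t-h|+|\Delta p_t|\le C(\tau/L+\beta_t),\qquad|\Delta M_t-2p_t\Delta p_t|\le C(\tau^2/L^2+\beta_t).$$

*Proof.* If only one exit is possible, both increments vanish. Otherwise, given the chosen exit $f_1$, the increments $\Delta p_t$ and $\Delta M_t$ are the averages over possible exits $f_2$ of the expectations of the two differences in (5). The term $f_2=f_1$ contributes zero.

Condition also on $f_3$. This does not change the probability that $z$ is bad. Explore the three unrevealed arms by walkers with independent noises, making the first $3\tau$ steps of each before continuing any of them.

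Suppose that $z$ is not bad. An arm that returns through one of the four half-edges then has fewer than $\tau$ steps. Hence $O$ is decided during the initial exploration.

On $O$, each of the four arms, including the revealed one, has at most $N$ steps. Any two of them form a guided trail for a suitable pairing at $z$, so their union satisfies conditions 1 and 2. In particular, from its $\tau$-th step on, no arm meets another arm. Condition 3 fails for one of the three walkers with probability at most $3Ne^{-\tau}$. When it holds, Lemma 2 shows that each walker follows its own process $\eta$ after step $3\tau$.

We may thus replace the three arms by these continuations, at a cost $O(\beta_t)$. Given the initial exploration and its noise, the continuations are independent. By (11), each leaves on the right with probability $h+O(\tau/L)$. This also holds for an arm that has already left, since $z$ is then within $3\tau$ of the corresponding face. Consequently
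$$\mathbb E[(\sigma_1-\sigma_2)\mathbf 1_O]=O(\tau/L+\beta_t),\qquad
\mathbb E[(\sigma_3-h)(\sigma_1-\sigma_2)\mathbf 1_O]=O(\tau^2/L^2+\beta_t).$$
These estimates bound $\Delta p_t$ and $\Delta M_t-2h\Delta p_t$.

The same argument, with one walker continuing the ray itself, gives $p_t=h+O(\tau/L+\beta_t)$. Combining the three estimates proves the lemma. ∎

Subtract $2/3$ of the second identity in (4) from the first. By Lemma 6, each step contributes $O(\tau^3/L^3+\beta_t)$.

The rays entering from the left arrive at any vertex at most $2d$ times in total. There are thus at most $2dLA$ steps altogether, and (13) gives
$$\sum_{e,t}\mathbb E\beta_t\le CAL^{-89}.\tag{15}$$
Also $\mathbb EI_e=\bar\mu/A=O(1/L)$. Summing over $e$, we obtain
$$\bar v=\tfrac23\bar\mu+O(A\tau^3/L^2).$$
Together with (1), this proves (2). ∎

*Proof of Gaussian fluctuations.*— We derive a differential equation for the characteristic function, as in the Stein–Tikhomirov method [14]. Put
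$$g=e^{\mathrm i\lambda(\mathcal C-\bar\mu)},\qquad\psi(\lambda)=\mathbb Eg,\qquad\Psi_t=\mathbb E[g|\mathcal H_t].$$

In the switching coupling, $\mathcal C(\omega)-\mathcal C(\omega')$ is determined by the four arms and has absolute value at most $2$. Hence
$$g(\omega)-g(\omega')=\mathrm i\lambda\,[\mathcal C(\omega)-\mathcal C(\omega')]\,g(\omega)+O(\lambda^2).$$

Conditioning on the arms and on the two pairs at $z$ amounts to prescribing a collection of pairs. In a uniform environment, each prescribed pair can be produced by at most one switch, and the result has the conditional law. A switch changes $\mathcal C$ by at most $2$.

Therefore $\mathbb E[g\,|\,\text{arms}]=\psi(\lambda)+O(|\lambda|N)$ whenever the arms have at most $4N$ steps in total. They can be longer only if $z$ is bad. It follows that
$$\Delta\Psi_t=\mathrm i\lambda\psi(\lambda)\,\Delta M_t+O(\lambda^2N+|\lambda|\beta_t).$$

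Multiply by $\Delta p_t$, take expectations, and sum over $t$ and $e$. Martingale orthogonality and (15) give
$$\mathbb E[(\mathcal C-\bar\mu)g]=\mathrm i\lambda\bar v\,\psi(\lambda)+O\bigl(LA(\lambda^2N+|\lambda|L^{-90})\bigr).$$
By (1) and (2), $LA=O(L^2\bar v)$. Thus $\phi(x)=\psi(x/\sqrt{\bar v})$ satisfies
$$\phi'(x)=-x\phi(x)+O\bigl(x^2L^2N\bar v^{-1/2}+|x|L^{-88}\bigr).$$
Since $\bar v\ge cL^{9(d-1)/10-1}$ and $d$ is large, the error tends to zero uniformly on bounded intervals. With $\phi(0)=1$, this gives $\phi(x)\to e^{-x^2/2}$ and proves (3). ∎

## References

[1] F. Bonetto, J. L. Lebowitz and L. Rey-Bellet, *Fourier's law: a challenge to theorists*, in *Mathematical Physics 2000* (Imperial College Press, 2000).

[2] Th. W. Ruijgrok and E. G. D. Cohen, *Deterministic lattice gas models*, Phys. Lett. A **133**, 415 (1988).

[3] R. Lefevere, *Fick's law in a random lattice Lorentz gas*, arXiv:1404.5694.

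[4] Y. Chiffaudel and R. Lefevere, *The mirrors model: macroscopic diffusion without noise or chaos*, arXiv:1506.04727.

[5] R. Lefevere, multiscale analysis of the conductivity of the mirror model (2025), as described in [6].

[6] R. Lefevere and H. Tasaki, *Hierarchical Lorentz mirror model: normal transport and a universal 2/3 mean–variance law*, arXiv:2602.07988.

[7] A. Nahum, P. Serna, A. M. Somoza and M. Ortuño, *Loop models with crossings*, Phys. Rev. B **87**, 184204 (2013).

[8] R. Lefevere and I. Madrid, *Large deviations for the hierarchical Lorentz mirror model*, arXiv:2612.17868.

[9] D. Elboim, A. Gloria and F. Hernández, *Diffusivity of the Lorentz mirror walk in high dimensions*, arXiv:2505.01341.

[10] D. Elboim and A. Sly, *Infinite cycles in the interchange process in five dimensions*, arXiv:2211.17023.

[11] C. Lutsko and B. Tóth, *Invariance principle for the random Lorentz gas—beyond the Boltzmann–Grad limit*, Commun. Math. Phys. **379**, 589 (2020).

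[12] D. Elboim and G. Kozma, *Once-reinforced random walk in high dimensions*, arXiv:2601.17972.

[13] M. I. Gordin, *The central limit theorem for stationary processes*, Soviet Math. Dokl. **10**, 1174 (1969).

[14] A. N. Tikhomirov, *On the convergence rate in the central limit theorem for weakly dependent random variables*, Theory Probab. Appl. **25**, 790 (1981).
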